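\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Sineb}{\textup{Sine}_\beta}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Exact overcrowding asymptotics for the $\Sineb$ process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to a factor $1+o(1)$, the probability that the $\Sineb$ process has exactly $n$, or at least $n$, points in an interval of length $\lambda$. The formula is explicit and holds for every $\beta>0$. It is uniform as $n\to\infty$ over the whole overcrowding range $n\ge \frac{\lambda}{2\pi}+1$, from shrinking intervals to Gaussian fluctuations.
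\end{abstract}

\section{Introduction}

Fix $\beta>0$ and put $h=\beta/2$. The circular $\beta$-ensemble of size $m$ is the probability measure
\begin{equation}\label{cbe}
\frac1{Z_m}\prod_{i<j}|e^{i\theta_i}-e^{i\theta_j}|^\beta\prod_{j=1}^m\frac{d\theta_j}{2\pi},\qquad Z_m=\frac{\Gamma(1+mh)}{\Gamma(1+h)^m}.
\end{equation}
The points $m\theta_j$ converge in law to $\Sineb$, a stationary process of density $\frac1{2\pi}$ which is also the bulk limit of the Gaussian $\beta$-ensemble \cite{KS,VV1,Na}. Let $N(\lambda)$ count its points in $[0,\lambda]$, and let $N_m(\vartheta)$ count the points of (\ref{cbe}) in an arc of length $\vartheta$. Thus $N_m(\lambda/m)\Rightarrow N(\lambda)$. We write $P_n=\PP(N(\lambda)=n)$.

Holcomb and Valk\'o \cite{HV2} proved that for bounded $\lambda$ and large $n$,
\[
\log \PP(N(\lambda)\ge n)=-\tfrac\beta2n^2\log\tfrac n\lambda+O\big(n^2+n\log n\log\tfrac n\lambda\big).
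\]
We replace the error term by explicit terms plus $o(1)$, and we remove the restriction on $\lambda$.

Some notation is needed. Put
\[
r=\frac\lambda2,\qquad \kappa=h+\frac1h,\qquad d=\frac{1-h}{2h}.
\]
For $0<k<1$ let $K,E$ be the complete elliptic integrals of modulus $k$, and $K',E'$ those of modulus $\sqrt{1-k^2}$. Define
\begin{equation}\label{par}
b=\frac rk,\quad a=b^2-r^2,\quad x=\frac{bE}\pi,\quad v=b(K'-E'),\quad \tau=\frac{K}{\pi K'},\quad I=\frac{xv}2-\frac a8.
\end{equation}
As $k$ decreases from $1$ to $0$, $x$ increases from $\frac\lambda{2\pi}$ to $\infty$ and $v$ increases from $0$ to $\infty$. Let $\Gamma_2$ be Barnes' double gamma function with periods $1,h$, normalized by $\log\Gamma_2(u)=\partial_t|_{t=0}\sum_{i,j\ge0}(u+i+jh)^{-t}$. Set
\[
\cB(s)=\frac{\Gamma_2(1)^4}{|\Gamma_2(1+is)|^4}\exp\Big(\frac{s^2}h(2\log s-3)\Big),\qquad s>0.
\]

\begin{theorem}\label{main}
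Choose $k$ so that $x=n$, that is, $E/k=2\pi n/\lambda$. As $n\to\infty$, uniformly in $0<\lambda\le2\pi(n-1)$,
\begin{align}
\PP(N(\lambda)=n)&\sim \cB\Big(\frac{hv}{2\pi}\Big)\sqrt{\frac{\pi h}{4kK}}\;k^{\frac\kappa{12}}\Big(\frac{\pi a}{4rv}\Big)^{\frac\kappa3-1}\exp\Big(-hI-\frac{hd^2}{2\tau}\Big),\label{eq}\\
\PP(N(\lambda)\ge n)&\sim \PP(N(\lambda)=n)\sum_{j\ge0}\exp\Big(-hvj-\frac{hj^2}{2\tau}\Big).\label{geq}
\end{align}
If $\lambda\le c_0n$ with a fixed $c_0<2\pi$, both relative errors are $O(n^{-1}\log^Cn)$.
\end{theorem}

When $(n-\frac\lambda{2\pi})/\log n\to\infty$ we have $v\to\infty$. The sum in (\ref{geq}) then tends to $1$, and $\cB$ may be replaced by the elementary expression (\ref{Basym}) below. In the regime of \cite{HV2} the elliptic integrals disappear as well.

\begin{corollary}\label{cor}
Let $\hat n=n+\frac1\beta-\frac12$ and $C_\beta=\Gamma_2(1)^4h^{\frac\kappa3-\frac12}2^{\frac12-\frac\kappa6}$. If $n\to\infty$ and $\lambda=o(\sqrt n)$, then
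\[
\PP(N(\lambda)\ge n)\sim C_\beta\,\hat n^{\frac{7\kappa}{12}-\frac32}\lambda^{\frac12-\frac\kappa4}\exp\Big(-\frac\beta2\hat n^2\Big(\log\frac{16\hat n}\lambda-\frac32\Big)-\frac{\beta\lambda^2}{128}\Big).
\]
\end{corollary}

Dyson \cite{Dy} and Fogler and Shklovskii \cite{FS} studied $P_n$ for large $n$ and $\lambda$ by Coulomb fluid heuristics. For $n$ proportional to $\lambda$, the leading term in the exponent is given by the large deviation principle of \cite{HV1}, with an error $o(\lambda^2)$. Dumaz and Malvy \cite{DM} adapted \cite{HV2} to obtain a tail bound for $n\ge C\lambda$. Bourgade, Sodin and Zeitouni \cite{BSZ} proved a local law and tail bounds for the deviations of $N(\lambda)$.

Results with exact constants are known at the two ends of our range. For a \emph{fixed} number of merging points, Assiotis and Najnudel \cite{AN} found the leading behavior of the correlation functions, and Fang \cite{Fa} found the next term. Chhaibi, M\'eliot, Najnudel and Nikeghbali \cite{CMNN} proved Fisher--Hartwig asymptotics for (\ref{cbe}), which include fixed exponential moments of the count in a fixed arc. Their result enters our proof only in the window $n-\frac\lambda{2\pi}=O(\log n)$. Outside that window the constant comes from Selberg's integral, and the two determinations agree.

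We work with the following description of $N(\lambda)$. It is the stochastic sine equation of Valk\'o and Vir\'ag, with the phase halved and time rescaled. From now on $\eps=1/h$.

\begin{theorem}[\cite{VV1}]\label{sde}
Let $r_t=re^{-t}$ and
\[
d\phi_t=r_t\,dt+\sqrt{2\eps}\,\sin\phi_t\,dB_t .
\]
If $\phi_0=0$, then $\phi_\infty=\lim_{t\to\infty}\phi_t$ exists a.s.\ and $\phi_\infty/\pi$ has the law of $N(2r)$.
\end{theorem}

Adding $\pi$ to $\phi_0$ shifts the law of the path by $\pi$. Solutions driven by the same Brownian motion stay ordered. For any $\phi_0$, the martingale $\phi_t-\int_0^tr_u\,du$ is bounded below, so it converges and has finite quadratic variation. Hence $\phi_\infty\in\pi\ZZ$. The path switching argument of Karlin and McGregor \cite{KM} gives a useful first consequence.

\begin{lemma}\label{lc}
If $j\ge i+2$ then $P_iP_j\le P_{i+1}P_{j-1}$. In particular $(P_n)$ is log-concave and has no internal zeros.
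\end{lemma}
\begin{proof}
Run independent solutions from $0$ and from $\pi$. With probability $P_jP_i$ their limits are $j\pi$ and $(i+1)\pi$, respectively, and on this event they meet. Exchanging the paths after their first meeting preserves the joint law. It produces the limits $(i+1)\pi$ and $j\pi$, an event of probability $P_{i+1}P_{j-1}$.
\end{proof}

The tilted laws $Q_n\propto e^{\nu n}P_n$ inherit this property. We will use Bender's lemma \cite{Be}: if such laws on $\ZZ$ satisfy a central limit theorem with centering $\mu$ and scale $\varsigma\to\infty$, then
\begin{equation}\label{llt}
\sup_j\big|\sqrt{2\pi}\,\varsigma\,Q_j-e^{-(j-\mu)^2/2\varsigma^2}\big|\to0 .
\end{equation}

Section 2 computes $P_n$ for very short intervals. Section 3 carries this information to intervals of any length, using an explicit approximate solution of the backward equation of the diffusion. Section 4 proves Theorem \ref{main}. The constants $c,C$ may depend on $\beta$ and may change between occurrences.

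\section{Short interval estimates}

\subsection{Special functions}

We use the following standard facts \cite{Ba,Ru}: $\Gamma_2(u+h)=\sqrt{2\pi}\,\Gamma_2(u)/\Gamma(u)$, $\Gamma_2(h)=\sqrt h\,\Gamma_2(1)$, and, for large $X$ with $|\arg X|\le3\pi/4$,
\begin{equation}\label{stir}
\log\Gamma_2\big(X+\tfrac{1+h}2\big)=-\frac{X^2}{2h}\Big(\log X-\frac32\Big)+\frac\kappa{24}\log X+O(|X|^{-2}).
\end{equation}
Taking $X=is+hd$ and using $hd^2=(\kappa-2)/4$ gives
\begin{equation}\label{Basym}
\cB(s)=\Gamma_2(1)^4s^{\frac\kappa3-1}e^{-2\pi ds}\,(1+O(1/s)),\qquad s\to\infty .
\end{equation}

We regard the quantities (\ref{par}) as functions of $(r,v)$, and write $D=r\partial_r$ for differentiation at fixed $v$. Let $\sigma=\sin^2\phi$ and $\omega=\sqrt{r^2+a\sigma}$. Then
\begin{equation}\label{ints}
v=\int_0^\pi\frac{a\,d\phi}{2(\omega+r)},\qquad T:=\int_0^\pi\frac{d\phi}\omega=\frac{2K'}b,\qquad x=\frac1\pi\int_0^{\pi/2}\sqrt{a+r^2\cos^2u}\,du .
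\end{equation}
For the first formula, write the integrand as $(\omega-r)/2\sigma$ and integrate by parts. At fixed $r$ we get $\partial_av=T/4$ and $\partial_ax=K/2\pi b$, so $\partial_vx=\tau$. Also
\begin{equation}\label{vT}
v/2\le aT/4\le v .
\end{equation}
Put $G=xv-I=xv/2+a/8$. Legendre's relation says that $x-v\tau=1/T$, and $G$ is homogeneous of degree $2$ in $(r,v)$. Therefore
\begin{equation}\label{G}
\partial_vG=x,\qquad \partial_v^2G=\tau,\qquad DG=a/4 .
\end{equation}
Finally, define
\[
\cA=\sqrt\pi\,\Gamma_2(1)^4\,(rT)^{-\frac12}\,k^{\frac\kappa{12}}\Big(\frac{ha}{8r}\Big)^{\frac\kappa3-1}.
\]
By (\ref{Basym}), the right side of (\ref{eq}) equals, as $v\to\infty$,
\begin{equation}\label{target}
\cA\sqrt{\frac h{2\pi\tau}}\exp\Big(-h\Big(I+dv+\frac{d^2}{2\tau}\Big)\Big)(1+O(1/v)).
\end{equation}

\subsection{Bounds that are uniform in the number of points}

Let $\mu_n=n+hn(n-1)$ and
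\[
A_n=\frac{h^{\mu_n}}{(2\pi)^n}\prod_{j=0}^{n-1}\frac{\Gamma(1+jh)^3\,\Gamma((j+1)h)}{\Gamma(1+(n+j)h)\,\Gamma(2+(n+j-1)h)} .
\]

\begin{proposition}\label{short}
For all $n\ge1$ and $\lambda>0$ we have $\PP(N(\lambda)\ge n)\le A_n\lambda^{\mu_n}$. If $nh\ge2$, then $P_n\ge(1-C\lambda^2)A_n\lambda^{\mu_n}$.
\end{proposition}

\begin{proof}
Consider (\ref{cbe}) and the arc $[-r/m,r/m]$, with $m$ large. Single out $n$ points $\theta_i$ in the arc, and call the other $l=m-n$ points $y_j$. Their interaction is $\prod_iX(\theta_i)^\beta$, where $X(\theta)=\prod_j|e^{i\theta}-e^{iy_j}|$.

Suppose first that we replace this interaction by $X(0)^{\beta n}$ and let the $y_j$ range over the whole circle. By Morris' integral \cite[Ch.~4]{Fo}, the $y$-integral divided by $Z_m$ is
\[
\Gamma(1+h)^n\prod_{j=0}^{n-1}\frac{\Gamma(1+jh)}{\Gamma(1+(n+j)h)}\cdot\frac{\Gamma(1+(m+j)h)}{\Gamma(1+(m-j)h)} .
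\]
The last ratios have product $\sim(mh)^{hn(n-1)}$ as $m\to\infty$. By Selberg's integral, the $\theta$-integral is asymptotic to
\[
\frac{(\lambda/m)^{\mu_n}}{(2\pi)^n}\prod_{j=0}^{n-1}\frac{\Gamma(1+jh)^2\,\Gamma(1+(j+1)h)}{\Gamma(2+(n+j-1)h)\,\Gamma(1+h)} .
\]
The product of these two expressions with $\binom mn$ tends to $A_n\lambda^{\mu_n}$. Since $\prod_iX(\theta_i)^\beta\le\frac1n\sum_iX(\theta_i)^{\beta n}$, the upper bound follows from rotation invariance and a union bound.

For the lower bound, let $\EE^*$ refer to the law of the $y_j$ with density proportional to $X(0)^{\beta n}\prod_{i<j}|e^{iy_i}-e^{iy_j}|^\beta$. Put
\[
c_j=\cot(y_j/2),\qquad Y_1=\sum_j c_j,\qquad Y_2=\sum_j(1+c_j^2).
\]
We integrate by parts along the vector fields $\sum_jc_j\partial_{y_j}$ and $Y_1\sum_j\partial_{y_j}$. (Identities of this kind are also used in \cite{Fa}.) As $\beta n\ge4$, all terms are integrable and there are no boundary terms. Using $(c_j-c_i)\cot\frac{y_j-y_i}2=-1-c_ic_j$ we obtain
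\[
nh(\EE^*Y_2-l)=\tfrac12\EE^*Y_2+h\sum_{i<j}\EE^*(1+c_ic_j),\qquad nh\,\EE^*Y_1^2=\tfrac12\EE^*Y_2 .
\]
The sum over $i<j$ is at most $(l^2+\EE^*Y_1^2)/2$. Hence $\EE^*Y_2\le Cm^2/n$.

Let $H$ be the event that $|c_j|\tan(r/2m)\le\frac12$ for all $j$. Its complement has probability at most $Cr^2/n$. On $H$ no $y_j$ lies in the arc, and for $\theta$ in the arc
\[
\log\frac{X(\theta)}{X(0)}=\sum_j\log\Big(\cos\frac\theta2-c_j\sin\frac\theta2\Big)\ge-Y_1\tan\frac\theta2-\frac{Cr^2}{m^2}Y_2 .
\]
By reflection symmetry $\EE^*[Y_1\mathbf 1_H]=0$. So $e^t\ge1+t$ gives
\[
\EE^*\Big[\mathbf 1_H\prod_{i=1}^n\big(X(\theta_i)/X(0)\big)^\beta\Big]\ge1-Cr^2 .
\]
Integrate over the $\theta_i$ and let $m\to\infty$.
\end{proof}

The shift relation for $\Gamma_2$ turns $A_n$ into
\[
A_n=h^{\mu_n+\frac12}\,\frac{\Gamma_2(1)^4\,\Gamma_2(1+2nh)\,\Gamma_2(2+(2n-1)h)}{\Gamma_2(1+nh)^4\,\Gamma_2((n+1)h)\,\Gamma_2(2+(n-1)h)} .
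\]
Let $X=h(n+d)$. After subtracting $\frac{1+h}2$, the large arguments are $2X\pm\frac{h-1}2$ in the numerator, and $X$ and $X\pm(h-1)$ in the denominator. Since $\mu_n=h(n+d)^2-hd^2$, (\ref{stir}) yields
\begin{equation}\label{An}
A_n\lambda^{\mu_n}=\Lambda(n+d)\,e^{-hI_0(n+d)}(1+O(1/n)),
\end{equation}
where
\[
\Lambda(x)=C_\beta\,x^{\frac{7\kappa}{12}-\frac32}\lambda^{\frac12-\frac\kappa4},\qquad I_0(x)=x^2\Big(\log\frac{8x}r-\frac32\Big).
\]
In particular, all exponential moments of $N(\lambda)$ are finite.

\begin{lemma}\label{match}
Suppose that $x=x(r,v)$ is large and $r\le1/x$. For integers $n$ such that $y=n+d-x$ satisfies $|y|\le\log x$,
\[
P_n\,e^{hv(n+d)}=\cA\,e^{hG}\sqrt{\frac h{2\pi\tau}}\;e^{-hy^2/2\tau}\Big(1+O\Big(\frac{\log^3x}x\Big)\Big).
\]
\end{lemma}
\begin{proof}
As $k\to0$ we have $K,E=\frac\pi2+O(k^2)$, while $K'-\log\frac4k$ and $E'-1$ are $O(k^2\log\frac1k)$. Hence $b=2x(1+O(k^2))$ and
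\begin{equation}\label{AL}
\cA\sqrt{h/2\pi\tau}=\Lambda(x)(1+O(k^2)).
\end{equation}
The same expansions show that $I-I_0(x)$, $v-I_0'(x)$ and $1/\tau-I_0''(x)$ are $O(r^2\log(x/r))=O(1/x)$. By Proposition \ref{short} and (\ref{An}),
\[
P_n=\Lambda(x+y)e^{-hI_0(x+y)}(1+O(1/x)).
\]
Expand around $x$, using $I_0'''(x)=2/x$ and $G=xv-I$.
\end{proof}

\section{Exponential moment estimates}

We prove one estimate for large exponents and one for bounded exponents. The symbol $\delta_v$ stands for $Cv^{-1}\log^Cv$. For real $\theta$ put $\theta_j=\theta+2\pi\eps j$ and
\begin{equation}\label{Xi}
\Xi(\theta)=\sum_{j\in\ZZ}e^{ih\theta_j(x-d)-h\tau\theta_j^2/2}=\sqrt{\frac h{2\pi\tau}}\sum_{n\in\ZZ}e^{ih\theta n-h(n+d-x)^2/2\tau}.
\end{equation}
The second equality is Poisson summation.

\begin{proposition}\label{large}
For large $v$, uniformly in $r\ge1/v$ and $|\theta|\le\pi\eps$,
\[
\EE\,e^{h(v+i\theta)N(2r)}=\cA\,e^{hG-hdv}\big(\Xi(\theta)+O(\delta_v)\big).
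\]
\end{proposition}

\begin{proposition}\label{bdd}
As $\lambda\to\infty$, locally uniformly in $s\in\mathbb R$,
\[
\EE\,e^{2\pi sN(\lambda)}\sim e^{s\lambda}(h\lambda)^{2s^2/h}\frac{\Gamma_2(1)^4}{|\Gamma_2(1+is)|^4}.
\]
\end{proposition}

For $\beta=2$ and large \emph{negative} exponents, theta functions like (\ref{Xi}) appear in \cite{BDIK}.

\subsection{An approximate solution of the backward equation}

The pair $(r_t,\phi_t)$ has generator $\mathcal L=-D+r\partial_\phi+\eps\sigma\partial_\phi^2$. For fixed $v$ we look for an approximate solution of $\mathcal LV=0$ of the form
\begin{equation}\label{V}
V_v(r,\phi)=\cA\exp\big(h(G+S_0+S_1+S_2)\big),\qquad S_j=\int_0^\phi p_j\,d\phi .
\end{equation}
The leading term corresponds to the change of measure in \cite{HV1}. Refining a change of measure by correction terms was the method of \cite{VV2} for large gaps.

For $\pi$-periodic $f$ write
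\[
\dot f=\omega\,\partial_\phi f,\qquad \langle f\rangle=\frac1T\int_0^\pi f\,\frac{d\phi}\omega ,
\]
so that $\langle\dot f\rangle=0$. Define successively
\begin{equation}\label{ps}
\begin{gathered}
p_0=\frac a{2(\omega+r)},\qquad \omega p_1=DS_0-\eps\sigma\partial_\phi p_0,\\
\rho=\sigma p_1^2+\eps\sigma\partial_\phi p_1-DS_1,\qquad \omega p_2=\langle\rho\rangle-\rho .
\end{gathered}
\end{equation}
By (\ref{ints}), $S_0(\phi+\pi)=S_0(\phi)+v$, so $DS_0$ is periodic. Since $p_1$ is odd and periodic, $S_1$ is periodic. So is $S_2$, by the definition of $p_2$. Thus $V_v$ is smooth and
\begin{equation}\label{quasi}
V_v(r,\phi+\pi)=e^{hv}V_v(r,\phi).
\end{equation}
The next identity is the reason for the choice of $\cA$.

\begin{lemma}\label{key}
We have $h\langle\rho\rangle=D\log\cA$. Consequently
\[
\mathcal LV_v=h\cR V_v,\qquad \cR=\sigma\big(2p_1p_2+p_2^2+\eps\partial_\phi p_2\big)-DS_2 .
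\]
\end{lemma}

\begin{proof}
We have $rp_0+\sigma p_0^2=a/4=DG$ and $r+2\sigma p_0=\omega$. Given (\ref{ps}), the second claim therefore follows from the first by substitution.

\emph{Notation.} Let $z=r/\omega$ and $w=1-z^2=a\sigma/\omega^2$. Direct differentiation gives
\begin{equation}\label{ode}
\dot z^2=w(b^2z^2-r^2),\qquad \ddot z=(b^2+r^2)z-2b^2z^3,\qquad \ddot w=2a-4(a+b^2)w+6b^2w^2 .
\end{equation}
Put $g=b^2\langle w\rangle$. Define $J$ and $\Theta$, both vanishing at $\phi=0$, by $\dot J=g-b^2w$ and $\dot\Theta=J$. They are periodic, and $J$ is odd.

\emph{The first correction.} Applying $D$ to $rp_0+\sigma p_0^2=a/4$ gives $(DS_0)^{\displaystyle\cdot}=Da/4-rp_0$, where $rp_0=\frac{az}{2(1+z)}$. By (\ref{ode}), the function $\chi=-\frac12\big(J+\frac{\dot z}{1+z}\big)$ satisfies $\dot\chi=\frac{a-g}2-rp_0$. Both $DS_0$ and $\chi$ are periodic and vanish at $0$. Hence $Da=2(a-g)$ and $DS_0=\chi$. It follows that
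\begin{equation}\label{Ds}
D\log\omega=1-\frac{gw}a,\qquad Dz=\frac{gzw}a,\qquad D\log k=\frac g{b^2},\qquad D\log(rT)=\frac{g^2}{ab^2}.
\end{equation}
Also $\sigma\partial_\phi p_0=\frac{(1-z)\dot z}{2z(1+z)}$. With $\eta=1-2\eps$ and $M(z)=\eta\log(1+z)+\eps\log z$ we obtain
\begin{equation}\label{f1}
f_1:=\omega p_1=-\tfrac12(J+\dot M),\qquad S_1=-\tfrac12\big(\Theta+M(z)-M(1)\big).
\end{equation}

\emph{The derivative of $\Theta$.} We claim that
\begin{equation}\label{DT}
DJ=\Big(1-\frac{g^2}{ab^2}\Big)J-\frac g{2a}\dot w,\qquad D\Theta=-\frac g{2a}\Big(\frac{J^2}{b^2}+w\Big).
\end{equation}
All four sides are periodic and vanish at $0$, so it is enough to compare dot derivatives. For this we use
\[
(Df)^{\displaystyle\cdot}=D\dot f-(1-gw/a)\dot f .
\]
By (\ref{ode}) and (\ref{Ds}), the dot derivative of either side of the first identity is a constant plus
\[
\Big(2g-b^2+\frac{2gb^2+g^2}a\Big)w-\frac{3gb^2}aw^2 .
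\]
The constants agree because both derivatives have mean zero. For the second identity, the first one gives $(D\Theta)^{\displaystyle\cdot}=DJ-(1-gw/a)J=-\frac g{ab^2}J\dot J-\frac g{2a}\dot w$, as required.

\emph{The average of $\rho$.} Let $L=w\,\partial_zM=\eta-z+\eps(z+1/z)$. By (\ref{Ds})--(\ref{DT}),
\[
a\rho=wf_1^2+\eps w\Big(\dot f_1+\frac{\dot z}zf_1\Big)-\frac g4\Big(\frac{J^2}{b^2}+w\Big)+\frac g2zL .
\]
After an integration by parts, the second term has mean $\eps\langle f_1\dot z(z+1/z)\rangle$. Now insert (\ref{f1}). The terms quadratic in $J$ add up to $-J^2\dot J/4b^2$, which has mean zero. The terms linear in $J$ add up to $\frac12J\dot z(\eta-z)$, whose mean is $-\frac12\langle\dot J(\eta z+w/2)\rangle$. Therefore
\begin{align*}
a\langle\rho\rangle=\Big\langle&\tfrac14(b^2z^2-r^2)\big((\eta-z)^2-\eps^2(z+1/z)^2\big)\\
&-\tfrac12(g-b^2w)\big(\eta z+\tfrac w2\big)-\tfrac14gw+\tfrac12gzL\Big\rangle .
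\end{align*}
The part that is odd in $z$ equals $\eta\ddot z/2$ and has mean zero. For the even part, the definition of $g$ and the vanishing means of $(\dot z/z)^{\displaystyle\cdot}$ and $(z\dot z)^{\displaystyle\cdot}$ give
\[
b^2\langle z^2\rangle=r^2\langle z^{-2}\rangle=b^2-g,\qquad 3b^2\langle z^4\rangle=2(b^2+r^2)\langle z^2\rangle-r^2 .
\]
Substituting, we find
\[
\langle\rho\rangle=-\frac{\eps g^2}{2ab^2}+\frac{1+\eps^2}{12}\cdot\frac g{b^2}+\frac{1-3\eps+\eps^2}3\Big(1-\frac{2g}a\Big).
\]
By (\ref{Ds}) and $D\log(a/r)=1-2g/a$, this is $\eps D\log\cA$.
\end{proof}

\begin{lemma}\label{bounds}
The functions above extend holomorphically from $v$ to the disc $|\zeta-v|\le cv$. On this disc, for $\phi\in[0,\pi]$,
\begin{gather*}
v|\partial_\zeta\log\cA|+v|\partial_\zeta\log\tau|+|D\log\cA|\le C,\qquad |S_0|\le Cv,\\
|S_1|\le CK'^2,\qquad |S_2|\le C\frac{K'^3}b,\qquad |\cR|\le C\Big(\frac{K'^3}b+\frac{K'^4}{b^2}\Big).
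\end{gather*}
Here $K'$ and $b$ are evaluated at the real point $(r,v)$, and $c,C$ do not depend on that point.
\end{lemma}

\begin{proof}
Multiply $r$ and $a$ by complex numbers close to $1$. The positive integrands in (\ref{ints}), and that of $\partial_ax$, then change by factors uniformly close to $1$. Hence so do $v,T,\tau$ and $\cA$. By (\ref{vT}), $\partial\log v/\partial\log a\in[\frac12,1]$ at real points. The inverse function theorem thus gives $\log a$ as a holomorphic function of $(\log r,\log v)$ on a polydisc of fixed radius, on which it varies little. The first line of bounds follows, using Cauchy's estimate.

Let $\phi$ also move in a complex disc of radius $c\,\omega(\phi)/b$. Since $\omega\ge b|\sin\phi|$ at real points, $\omega$ still changes by a factor close to $1$. On the resulting polydisc,
\[
|\sigma/\omega^2|\le Cb^{-2},\qquad |z|+|1+z|^{-1}\le C,\qquad |\dot z/z|=|a\sin\phi\cos\phi/\omega|\le Cb .
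\]
Shrinking the polydisc finitely many times, we have three rules. Applying $D$ multiplies a bound by $C$. Applying a dot multiplies it by $Cb$. Integrating against $d\phi/\omega$ from $0$ multiplies it by $CK'/b$.

In this way $\dot J=O(b^2)$, then $J,f_1=O(bK')$, then $S_1=O(K'^2)$. Next,
\[
\rho=\frac\sigma{\omega^2}\Big(f_1^2+\eps\dot f_1+\eps\frac{\dot z}zf_1\Big)-DS_1=O(K'^2).
\]
So $f_2:=\omega p_2=O(K'^2)$ and $S_2=O(K'^3/b)$. The last bound follows from
\[
\cR=\frac\sigma{\omega^2}\Big(2f_1f_2+f_2^2+\eps\dot f_2+\eps\frac{\dot z}zf_2\Big)-DS_2 .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{large}}

\emph{Step 1: consequences of Lemma \ref{bounds}.} Let $v$ be large and $r\ge1/(ev)$. By (\ref{vT}) we have $v\asymp aK'/b$, whence $b\le C(r+v)$. As $K'\asymp1+\log(b/r)$, it follows that
\begin{equation}\label{sizes}
K'\le C\log(2+v/r)\le C\log v,\qquad b\ge\max(r,\,cv/\log v),\qquad \tau\ge c/\log v .
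\end{equation}
In particular $S_0,S_1,S_2=O(v)$ for $\phi\in[0,\pi]$. Splitting the integral at $r=v$, we also get
\begin{equation}\label{intR}
\int_{1/(ev)}^\infty\ \sup_{\phi,\ |\zeta-v|\le cv}|\cR|\ \frac{dr}r\le\delta_v .
\end{equation}

Let $u$ be real with $|u|\le C\log^2v$. By (\ref{G}) and Taylor's formula,
\[
\log\frac{V_{v+iu}(r,0)}{V_v(r,0)}=ihux-\frac{h\tau u^2}2+O\Big(\frac{|u|+\tau|u|^3}v\Big).
\]
The $S_j$ are real for real $v$, and their second $v$-derivatives are $O(1/v)$ for $\phi\in[0,\pi]$. Since $\tau u^2e^{-h\tau u^2/4}$ is bounded, we conclude, uniformly in $\tau$ and (by (\ref{quasi})) in real $\phi$, that
\begin{equation}\label{cplx}
V_{v+iu}(r,0)=\cA e^{hG}\big(e^{ihux-h\tau u^2/2}+O(|u|/v)\big),\qquad |V_{v+iu}(r,\phi)|\le CV_v(r,\phi).
\end{equation}

Put $\zeta_j=v+i\theta_j$ and
\[
U(r,\phi)=\EE\big[e^{h\zeta_0\phi_\infty/\pi}\,\big|\,r_0=r,\ \phi_0=\phi\big],\qquad W=\sum_{|j|\le\log^2v}e^{-hd\zeta_j}V_{\zeta_j},\qquad \bar V=e^{-hdv}V_v .
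\]
Both $U$ and $W$ are multiplied by $e^{h\zeta_0}$ when $\phi$ increases by $\pi$. By (\ref{cplx}) and the bound on $\tau$ in (\ref{sizes}),
\begin{equation}\label{W}
W(r,0)=\bar V(r,0)\big(\Xi(\theta)+O(\delta_v)\big).
\end{equation}
We have to prove the same estimate for $U(r,0)$.

\emph{Step 2: short intervals.} Let $1/(ev)\le r\le1/v$. Then $x\asymp v/\log v$, $a\asymp v^2/\log^2v$ and $\tau\asymp1/\log v$, and Lemma \ref{match} applies. In the sum $U(r,0)=\sum_nP_ne^{h\zeta_0n}$, use that lemma for $|n+d-x|\le\log x$.

At either end of this window the terms have modulus at most $e^{-c\log^3v}\bar V(r,0)$, and the ratio of the last modulus to the preceding one is below $1/2$. By Lemma \ref{lc} the terms outside the window decrease at least as fast, so they are negligible. The second form of (\ref{Xi}) now gives
\[
U(r,0)=\bar V(r,0)(\Xi(\theta)+O(\delta_v)).
\]
Combining this with (\ref{W}), and using $|\Xi|\le C\log v$, we get
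\begin{equation}\label{term}
|U-W|\le\delta_v\bar V,\qquad |U|\le C(\log v)\bar V\qquad\text{on }[1/(ev),1/v]\times\pi\ZZ .
\end{equation}

\emph{Step 3: longer intervals.} Start $X_t=(r_t,\phi_t)$ at $(r,0)$ with $r\ge1/v$. Let $t_0=\log(rv)$, so that $r_{t_0}=1/v$, and let
\[
t_*=\min\big(t_0+1,\ \inf\{t\ge t_0:\phi_t\in\pi\ZZ\}\big).
\]
On bounded time intervals $\phi_t$ has all exponential moments, so Dynkin's formula applies to $V_\zeta$. Lemma \ref{key}, (\ref{intR}) and Gronwall's inequality give $\EE\bar V(X_{t\wedge t_*})\le C\bar V(X_0)$ for all $t$. Lemma \ref{key} holds for complex $\zeta$ by analytic continuation. Using it together with (\ref{intR}) and (\ref{cplx}), we get
\[
|\EE W(X_{t_*})-W(X_0)|\le\delta_v\bar V(X_0).
\]
The strong Markov property gives $\EE U(X_{t_*})=U(X_0)$. It remains to bound $\EE|U-W|(X_{t_*})$.

If $\phi_{t_*}\in\pi\ZZ$, then $|U-W|(X_{t_*})\le\delta_v\bar V(X_{t_*})$ by (\ref{term}).

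Otherwise $r_{t_*}=1/(ev)$, and $\phi_{t_0}$ and $\phi_{t_*}$ lie in the same interval $(j\pi,(j+1)\pi)$. By the ordering of solutions, $|U(X_{t_*})|$ is at most the value of $U$ at $(r_{t_*},(j+1)\pi)$ for $\theta=0$. Use (\ref{term}) for this value, (\ref{cplx}) for $W$, and the bounds $S_i=O(v)$ on $[0,\pi]$ and $D\log\cA=O(1)$. This gives
\[
(|U|+|W|)(X_{t_*})\le\exp\big(Cv+hG(\tfrac1{ev},v)-hG(\tfrac1v,v)\big)\,\bar V(X_{t_0}).
\]
In this range $DG=a/4\ge cv^2/\log^2v$, so the right side is at most $e^{-v}\bar V(X_{t_0})$.

Taking expectations, $|U-W|(X_0)\le\delta_v\bar V(X_0)$. With (\ref{W}) this proves the proposition.\qed

\subsection{Proof of Proposition \ref{bdd}}

We use two results about (\ref{cbe}). The first is the Fisher--Hartwig theorem of \cite{CMNN}, in the case of two opposite real argument weights and no modulus weights. It says that for fixed $\vartheta\in(0,2\pi)$ and $s\in\mathbb R$, as $m\to\infty$,
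\begin{equation}\label{FH}
\EE\,e^{s(2\pi N_m(\vartheta)-m\vartheta)}\sim\Big(2\sin\frac\vartheta2\Big)^{2s^2/h}\prod_{j=0}^{m-1}\frac{\Gamma(1+jh)^4}{|\Gamma(1+jh+is)|^4}.
\end{equation}
By (\ref{stir}), the product is asymptotic to $(hm)^{2s^2/h}\Gamma_2(1)^4/|\Gamma_2(1+is)|^4$.

The second is the Pr\"ufer representation of \cite{KS}. Let $\gamma_j$, $j\ge0$, be independent and rotation invariant in the unit disc, with $|\gamma_j|^2\sim\mathrm{Beta}(1,h(j+1))$. Put
\[
\psi_0=\vartheta,\qquad \psi_{j+1}=\psi_j+\vartheta+2\,\mathrm{Im}\log\frac{1-\gamma_j}{1-\gamma_je^{i\psi_j}} .
\]
Then $N_m(\vartheta)$ has the law of $\lfloor\psi_{m-1}/2\pi+\xi\rfloor$, where $\xi$ is independent and uniform on $[0,1]$.

Our task is to exchange the limits $m\to\infty$ and $\vartheta\to0$. We do this by summation by parts, a device used in this setting in \cite{Ki,FTW,CMNN}. All estimates below are uniform in $\vartheta\in(0,1]$ and locally uniform in $s$.

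Let $F_j(u)=\EE e^{u(\psi_j-(j+1)\vartheta)}$, and fix $u=s+il$ with $l\in\ZZ$. Given $\psi_j$, the increment $\psi_{j+1}-\psi_j-\vartheta$ is centered and bounded by $C|\gamma_j|$. Its variance is $4(1-\cos\psi_j)/hj+O(j^{-3/2})$. Hence
\[
F_{j+1}(u)=\Big(1+\frac{2u^2}{hj}\Big)F_j(u)-\frac{u^2}{hj}\sum_\pm e^{\pm i(j+1)\vartheta}F_j(u\pm i)+O\big(j^{-3/2}F_j(s)\big).
\]
In particular, $F_{j+1}(u\pm i)-F_j(u\pm i)=O(F_j(s)/j)$. For $j\vartheta\ge1$, the corrected quantity
\[
\tilde F_j=F_j(u)+\frac{u^2}{hj}\sum_\pm\frac{e^{\pm i(j+1)\vartheta}}{e^{\pm i\vartheta}-1}F_j(u\pm i)=F_j(u)+O\Big(\frac{F_j(s)}{j\vartheta}\Big)
\]
therefore satisfies
\[
\tilde F_{j+1}=\Big(1+\frac{2u^2}{hj}\Big)\tilde F_j+O\big(j^{-1}(j\vartheta)^{-1/2}F_j(s)\big).
\]
Iterate from $j$ to $m\ge j$, with $j\vartheta$ large. Taking first $l=0$ and then general $l$, we get
\[
\frac{F_m(s)}{F_j(s)}=\Big(\frac mj\Big)^{2s^2/h}\big(1+O((j\vartheta)^{-1/2})\big),\qquad \frac{|F_m(s+il)|}{F_m(s)}\le C_l\Big(\Big(\frac jm\Big)^{2l^2/h}+(j\vartheta)^{-1/2}\Big).
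\]
The choice $j=\lceil\sqrt{m/\vartheta}\,\rceil$ shows that for $l\ne0$ the second ratio tends to $0$ as $m\vartheta\to\infty$.

Averaging over $\xi$ and expanding in a Fourier series gives
\[
\EE\,e^{s(2\pi N_m(\vartheta)-m\vartheta)}=\sum_{l\in\ZZ}\frac{\sinh^2\pi s}{\pi^2(s+il)^2}\,e^{ilm\vartheta}F_{m-1}(s+il).
\]
The coefficients are summable, the coefficient with $l=0$ is at least $1$, and $|F_{m-1}(s+il)|\le F_{m-1}(s)$. So the term $l=0$ dominates as $m\vartheta\to\infty$.

Let $\Phi(m,\vartheta)$ be this expectation divided by $(hm\vartheta)^{2s^2/h}$. We have shown that $\Phi(m',\vartheta)/\Phi(m,\vartheta)\to1$ as $m\vartheta\to\infty$, uniformly in $m'\ge m$. Letting $m'\to\infty$ and using (\ref{FH}),
\[
\Phi(m,\vartheta)\sim\Big(\frac{2\sin(\vartheta/2)}\vartheta\Big)^{2s^2/h}\frac{\Gamma_2(1)^4}{|\Gamma_2(1+is)|^4}\qquad\text{as }m\vartheta\to\infty .
\]
Finally, put $\vartheta=\lambda/m$ and let $m\to\infty$ with $\lambda$ large and fixed. The same estimate at $|s|+1$ provides uniform integrability.\qed

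\section{Proof of Theorem \ref{main}}

Let $v$ be determined by $x(r,v)=n$. It is enough to consider sequences of pairs $(n,\lambda)$ that fall into one of three cases.

\medskip\noindent\emph{Case 1: $r\le1/n$.} Here $v\ge n$. Lemma \ref{match} with $y=d$ shows that $P_n$ equals (\ref{target}) up to a relative error $O(n^{-1}\log^3n)$. The same lemma with $y=d+1$ gives $P_{n+1}/P_n\le2e^{-hv}$, since $2d+1>0$. By Lemma \ref{lc}, $\PP(N(\lambda)\ge n)=P_n(1+O(e^{-hv}))$, which proves (\ref{geq}).

\medskip\noindent\emph{Case 2: $r>1/n$ and $v\to\infty$.} We have $r\ge2/v$ for large $n$, because $r\le1$ forces $v\ge2n$. By (\ref{sizes}) and $\partial_vx=\tau$, there is $\hat v=v+O(\log v)$ with $x(r,\hat v)=n+d$. A hat will denote evaluation at $\hat v$. We claim that
\begin{equation}\label{shifted}
P_n\sim\hat\cA\sqrt{\frac h{2\pi\hat\tau}}\;e^{-h\hat I},\qquad P_{n+1}\le2e^{-h\hat v}P_n .
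\end{equation}
Apply Proposition \ref{large} at $\hat v$ and invert the Fourier series in $\theta$. For every integer $j$ this gives
\[
P_{n+j}\,e^{h\hat vj}=\hat\cA\,e^{-h\hat I}\Big(\sqrt{\frac h{2\pi\hat\tau}}\;e^{-hj^2/2\hat\tau}+O(\delta_v)\Big).
\]
If $\hat\tau\le v$, then (\ref{shifted}) follows, with relative error $O(\delta_v\sqrt{\hat\tau})=o(1)$.

If $\hat\tau>v$, use the first form of (\ref{Xi}), in which only $j=0$ matters. At $\theta=0$ the proposition gives $\EE e^{h\hat vN}\sim\hat\cA e^{h\hat G-hd\hat v}$. At $\theta=u/\sqrt{h\hat\tau}$ it shows that, under the law tilted by $e^{h\hat vN}$, the variable $(N-n)/\sqrt{\hat\tau/h}$ is asymptotically standard normal. Now (\ref{llt}) gives (\ref{shifted}).

As a function of $x$ at fixed $r$, the quantity $I$ has first two derivatives $v$ and $1/\tau$. By Lemma \ref{bounds}, its third derivative is $O(1/\tau^2v)$. Therefore
\[
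\hat I=I+dv+\frac{d^2}{2\tau}+O(\delta_v),\qquad \hat\cA\,\hat\tau^{-1/2}=\cA\,\tau^{-1/2}(1+O(\delta_v)).
\]
So (\ref{shifted}) and (\ref{target}) prove (\ref{eq}). Formula (\ref{geq}) follows from the second part of (\ref{shifted}) and Lemma \ref{lc}.

If $\lambda\le c_0n$ with $c_0<2\pi$, then $k$ stays away from $1$. Hence $v\ge cn$ and $\hat\tau\le C$, and the errors in Cases 1 and 2 are $O(n^{-1}\log^Cn)$.

\medskip\noindent\emph{Case 3: $v$ is bounded.} Since $b\ge2n$, we have $k\to1$ and $r\to\infty$. The expansions of the elliptic integrals at $k=1$ give, uniformly for bounded $v$,
\[
a\sim\frac{4rv}\pi,\qquad \tau=\frac1{\pi^2}\log\frac{4\pi r}v+o(1).
\]
Put $\nu=hv=2\pi s$. Integrating (\ref{G}) from $v=0$, where $x=r/\pi$ and $G=0$, we obtain
\[
x=\frac\lambda{2\pi}+\frac v{\pi^2}\Big(\log\frac{4\pi r}v+1\Big)+o(1),\qquad hG=s\lambda+\frac{2s^2}h\Big(\log\frac{h\lambda}s+\frac32\Big)+o(1).
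\]
Proposition \ref{bdd} thus says that $\EE e^{\nu N}\sim\cB(s)e^{hG}$.

Let $\varsigma^2=(h\pi^2)^{-1}\log\lambda$. The assumption $n\ge\frac\lambda{2\pi}+1$ forces $v\ge c/\log\lambda$, so $\tau/h\sim\varsigma^2$. Also $n=\frac\lambda{2\pi}+\nu\varsigma^2+O(1)$. Apply Proposition \ref{bdd} with $2\pi s$ replaced by $\nu+u/\varsigma$. It shows that under $Q_j\propto e^{\nu j}P_j$, the moment generating function of $(N-n)/\varsigma$ tends to $e^{u^2/2}$. By (\ref{llt}),
\[
P_n=Q_n\,e^{-\nu n}\,\EE e^{\nu N}\sim\cB(s)\sqrt{\frac h{2\pi\tau}}\;e^{-hI}.
\]
This is (\ref{eq}), because $k\to1$, $\pi a/4rv\to1$ and $\tau\sim2K/\pi^2\to\infty$.

For (\ref{geq}), write
\[
\frac{\PP(N(\lambda)\ge n)}{P_n}=\sum_{j\ge0}e^{-\nu j}\,\frac{Q_{n+j}}{Q_n}.
\]
Fix $R>1$. By (\ref{llt}), $Q_{n+j}/Q_n\sim e^{-hj^2/2\tau}$ uniformly in $0\le j\le R\varsigma$. The terms with $j\le\varsigma$ contribute at least $c\varsigma e^{-\nu\varsigma}$. The terms with $j>R\varsigma$, both here and in (\ref{geq}), contribute at most $C\varsigma e^{-\nu\varsigma}(e^{-R^2/2}+o(1))$, by the central limit theorem. Letting $R\to\infty$ completes the proof.\qed

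\begin{proof}[Proof of Corollary \ref{cor}]
For $r\le1/n$ the claim follows from Proposition \ref{short} and (\ref{An}). For $r>1/n$ we use (\ref{shifted}) and (\ref{AL}), so only $I$ needs to be expanded. At fixed $x$, (\ref{G}) and $E=\frac\pi2(1-k^2/4+O(k^4))$ give
\[
r\,\partial_rI=-\frac a4=-x^2+\frac{r^2}8+O(r^4/x^2).
\]
Moreover $I-I_0(x)\to0$ as $r\to0$. Hence $I=I_0(x)+r^2/16+O(r^4/x^2)$. Take $x=\hat n$ and note that $hr^2/16=\beta\lambda^2/128$.
\end{proof}

\end{document}
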